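\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb,fullpage}
\usepackage{hyperref}
\newcommand{\bC}{\mathbb{C}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\rd}{\mathrm{d}}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\bW}{\mathbf{W}}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\Mod}{mod}
\DeclareMathOperator{\Crit}{Crit}
\DeclareMathOperator{\Int}{int}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{mainth}{Theorem}
\newtheorem{maincoro}{Corollary}
\theoremstyle{definition}
\newtheorem*{notation}{Notation}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[Fatou, Lyubich and Brjuno]{Fatou, Lyubich and Brjuno: value distribution of iterated rational functions}
\author{Claude}
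\date{Autonomous unpublished manuscript}

\begin{abstract}
For every rational function $f$ of degree $d>1$, we show that the fixed points of $f^n$ equidistribute at the rate $o(nd^{-n})$ against $C^2$ test functions, and that no better rate holds in general. This removes the hypothesis H from a theorem of Okuyama and replaces his factor $\eta^n$ by the optimal $o(n)$. We obtain the same rate for the iterated preimages of every point that is not on a (super)attracting cycle. The main tool is a stable form of Fatou's bound on the multiplicity of a fixed point. It also proves the hypothesis H for all rational functions, and shows that every Siegel disk and every Herman ring of a rational function has a Brjuno rotation number.
\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

We start from a classical consequence of the fact that every immediate parabolic basin contains a critical value.

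\begin{theorem}[Fatou, see {\cite[\S10]{Milnor}}]\label{th:Fatou}
If a rational function $g$ of degree $>1$ has $\nu$ critical values, then every solution of $g(z)=z$ has multiplicity at most $\nu+1$.
\end{theorem}

Throughout, $f$ is a rational function of degree $d>1$ on $\bP^1=\bP^1(\bC)$. The iterate $f^n$ has degree $d^n$, but fewer than $2dn$ critical values. So its order of contact with the identity is only $O(n)$. We prove a version of Theorem \ref{th:Fatou} for approximate contact (Theorem \ref{th:key}). It takes over the role that Selberg's theorem plays in the work of Drasin--Okuyama \cite{DO} and Okuyama \cite{Oku}, and leads to the optimal rate of equidistribution of periodic points. By a separate argument we also improve their estimates for preimages.

\begin{notation}
We write $[z,w]$ for the chordal metric of diameter $1$, $\diam$ for the chordal diameter, and $\omega$ for the Fubini--Study form of mass $1$. Chordal and Euclidean open disks are $B[a,s]$ and $B(a,s)$, so that $\omega(B[a,s])=s^2$. The Julia, Fatou and critical sets of $f$ are $J(f)$, $F(f)$ and $\Crit(f)$. The chordal derivative of $f$ is $f^\#$, and $L>1$ is a chordal Lipschitz constant of $f$. The letter $C$ denotes large constants, which may change from line to line and depend only on $f$ unless we say otherwise.

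The equilibrium measure of $f$ is $\mu_f=\omega+\rd\rd^cg_f$, where $g_f$ is continuous and $\rd\rd^c\log|z|=\delta_0$ on $\bC$. If $a$ is a constant or the identity $\Id$, then $[f^n=a]$ is the sum of the Dirac measures at the solutions of $f^n=a$, with multiplicity, and
\[
 m(f^n,a):=\int_{\bP^1}\log\frac1{[f^n,a]}\,\omega\ge0
\]
is the mean proximity. Our sign is opposite to that in \cite{Oku}.
\end{notation}

We have
\begin{equation}\label{eq:potential}
 \rd\rd^c\bigl(\log[f^n,a]-g_f\circ f^n-g_f\circ a\bigr)=[f^n=a]-(d^n+\deg a)\mu_f,
\end{equation}
and hence, for every $C^2$ function $\phi$ on $\bP^1$,
\begin{equation}\label{eq:test}
 \biggl|\int_{\bP^1}\phi\Bigl(\frac{[f^n=a]}{d^n+\deg a}-\mu_f\Bigr)\biggr|
 \le\sup_{\bP^1}\Bigl|\frac{\rd\rd^c\phi}{\omega}\Bigr|\cdot\frac{m(f^n,a)+C}{d^n}.
\end{equation}

\subsection{Rate of equidistribution of iterated preimages}
The equidistribution of preimages is due to Brolin \cite{Brolin}, Lyubich \cite{Lyubich} and Freire--Lopes--Ma\~n\'e \cite{FLM}. If $a$ is not a superattracting periodic point, Drasin--Okuyama \cite{DO} proved $m(f^n,a)=O(\eta^n)$ for every $\eta>1$, and Okuyama \cite[Theorem 1]{Oku} improved this to $O(n)$. Hao--Ji \cite{HJ} found the resulting rate $O(nd^{-n})$ independently, and asked whether it is ever attained. Our first result shows that, for $C^2$ test functions, this can happen only on attracting cycles.

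\begin{mainth}\label{th:preimage}
For every rational function $f$ of degree $d>1$,
\[
 \sup_{a\in J(f)}m(f^n,a)=o(n)\quad\text{as }n\to\infty.
\]
A point $a\in\bP^1$ satisfies $m(f^n,a)=o(n)$ if and only if it is not an attracting or superattracting periodic point. For every such $a$, the left hand side of \eqref{eq:test} is $o(nd^{-n})$.
\end{mainth}

\begin{remark}
We do not determine the optimal order on $J(f)$. At a parabolic periodic point $m(f^n,a)$ grows at least like $\log n$, and we do not know whether $O(\log n)$ always holds on $J(f)$.
\end{remark}

\subsection{Rate of equidistribution of periodic points}
Lyubich \cite{Lyubich} proved that periodic points equidistribute towards $\mu_f$. For Lipschitz test functions, the rate $O((nd^{-n})^{1/2})$ is due to Favre--Rivera-Letelier \cite{FRL} over number fields and to Gauthier--Vigny \cite{GV} in general. For $C^2$ test functions, Okuyama \cite[Theorem 2]{Oku} proved $m(f^n,\Id)=O(\eta^n)$, $\eta>1$, assuming a form of the hypothesis H of Przytycki--Rivera-Letelier--Smirnov \cite{PRS}. Our main result has no hypothesis and gives the optimal order.

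\begin{mainth}\label{th:periodic}
For every rational function $f$ of degree $d>1$,
\begin{equation}\label{eq:main}
 m(f^n,\Id)=o(n)\quad\text{as }n\to\infty,
\end{equation}
so that, uniformly for $\phi$ in bounded subsets of $C^2(\bP^1)$,
\begin{equation}\label{eq:rate}
 \int_{\bP^1}\phi\Bigl(\frac{[f^n=\Id]}{d^n+1}-\mu_f\Bigr)=o(nd^{-n}).
\end{equation}
Conversely, let $d>1$ and let $\epsilon_n>0$ tend to $0$. Then there are a polynomial $f$ of degree $d$ and $\phi\in C^\infty(\bP^1)$ such that the left hand side of \eqref{eq:rate} is not $O(\epsilon_nnd^{-n})$. In particular, $m(f^n,\Id)$ is not $O(\epsilon_nn)$.
\end{mainth}

By interpolation, \eqref{eq:rate} gives the rate $o((nd^{-n})^{\beta/2})$ for $C^\beta$ test functions, $0<\beta\le2$.

\subsection{Rotation domains and the hypothesis H}
If $f$ has a rotation domain, then \eqref{eq:main} restricts its rotation number. We prove the sharp restriction.

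\begin{mainth}\label{th:Brjuno}
Let $\alpha$ be the rotation number of a Siegel disk or a Herman ring of a rational function of degree $>1$, and let $q_k$ be the denominators of its continued fraction convergents. Then $\alpha$ is a Brjuno number, that is,
\[
 \sum_k\frac{\log q_{k+1}}{q_k}<\infty.
\]
\end{mainth}

Together with Brjuno's theorem \cite{Brjuno}, this says that an irrationally indifferent cycle of a rational function of degree $>1$ is linearizable if and only if its rotation number is a Brjuno number. This is Douady's conjecture \cite{Douady}. It was proved by Yoccoz \cite{Yoccoz} for fixed points of quadratic polynomials, by Geyer \cite{Geyer} for saturated polynomials, and recently by Dudko--Luo--Zhang \cite{DLZ} for all polynomials, using pseudo-Siegel bounds. As far as we know, the cases of general rational functions and of Herman rings were open. Our proof does not use these results.

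The hypothesis H is not needed for Theorem \ref{th:periodic}, but the same tool proves it in a stronger form.

\begin{mainth}\label{th:H}
For every rational function $f$ of degree $>1$ and every $\eta>1$, there is $r>0$ such that the following holds for all large $n$. If $E$ is a set of fixed points of $f^n$ and $\diam f^j(E)\le r$ for $0\le j<n$, then $\#E\le\eta^n$.
\end{mainth}

The hypothesis H is this statement with $\eta^{-n}$ in place of $r$. Przytycki \cite{Prz25} proved it for unicritical polynomials. The form with fixed $r$ was proved by Binder--Makarov--Smirnov \cite{BMS} for polynomials without indifferent cycles, and they asked whether the latter assumption can be dropped. By \cite[Theorem C]{PRS}, the hypothesis H implies the following equality of pressures, which is therefore unconditional.

\begin{maincoro}
For every rational function $f$ of degree $>1$ and every $t\ge0$,
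\[
 \limsup_{n\to\infty}\frac1n\log\sum_{z\in J(f),\,f^n(z)=z}|(f^n)'(z)|^{-t}
 =\sup_\mu\Bigl(h_\mu(f)-t\int\log f^\#\,\rd\mu\Bigr),
\]
where $\mu$ ranges over the invariant probability measures on $J(f)$.
\end{maincoro}

Section \ref{sec:key} contains the stable form of Theorem \ref{th:Fatou}. Theorems \ref{th:preimage}--\ref{th:H} are proved in Sections \ref{sec:preimage}--\ref{sec:H}. These four sections depend only on Section \ref{sec:key}, except that Lemma \ref{lem:vanish} uses Theorem \ref{th:Brjuno}.

\section{A stable form of Fatou's theorem}\label{sec:key}

\subsection{Moduli of condensers}
Put $\cE(\chi;X):=\frac1{2\pi}\int_X|\nabla\chi|^2\rd x\rd y$ and $\cE(\chi):=\cE(\chi;\bP^1)$. Let $V\subset\bP^1$ be open with non-polar complement, and let $K\subset V$ be compact. A Lipschitz function $\chi\ge0$ is \emph{admissible} for $(K,V)$ if it has compact support in $V$ and $\chi\ge1$ on $K$. The modulus $\Mod(K,V)$ is the reciprocal of the infimum of $\cE(\chi)$ over admissible $\chi$. It is a conformal invariant, equals $\log(R/r)$ for concentric disks of radii $r<R$, and satisfies
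\begin{equation}\label{eq:Grotzsch}
 \Mod(K,V)\ge\Mod(K,U)+\Mod(K',V)\quad\text{if }K\subset U\subset K'\subset V.
\end{equation}
Let $G_V$ be the Green function of $V$, taken to be $0$ between distinct components. If $\Mod(K,V)$ is finite, it is the minimum of $\iint G_V\,\rd\sigma\rd\sigma$ over probability measures $\sigma$ on $K$, and the minimizer satisfies $\int G_V(z,\cdot)\rd\sigma\le\Mod(K,V)$ on $V$. See \cite{Landkof,Tsuji} for this classical material.

\begin{lemma}\label{lem:Green}
Suppose that $f$ is injective on the open set $V$, or that $\omega(V)\le1/2$, or that $V\subset F(f)$. Then
\begin{equation}\label{eq:Green}
 G_V(z,w)\le\log\frac1{[z,w]}+C.
\end{equation}
Every compact $K\subset V$ satisfies $\omega(K)\le Ce^{-2\Mod(K,V)}\omega(V)$. If $K$ is connected, then also $\diam K\le Ce^{-\Mod(K,V)}$.
\end{lemma}

\begin{proof}
If $f$ is injective on $V$, then $\int_{\bP^1\setminus V}f^*\omega\ge d-1$, so $\omega(\bP^1\setminus V)\ge L^{-2}$. Thus in all three cases $\bP^1\setminus V$ carries a probability measure $\sigma$ (normalized area, or $\mu_f$) with $\int\log(1/[z,\cdot])\rd\sigma\le C$ for all $z$. Extended by $0$, the function $G_V(\cdot,w)$ agrees off a polar set with
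\[
 \log\frac1{[\cdot,w]}+\int\log[\cdot,y]\,\rd\beta(y)+b,
\]
where $\beta$ is harmonic measure and $b$ is a constant. Integration against $\sigma$ gives $b\le C$, and \eqref{eq:Green} follows.

So $\Mod(K,V)-C$ is at most the least chordal logarithmic energy of a probability measure on $K$. This gives the diameter bound, and also $\omega(K)\le Ce^{-2\Mod(K,V)}$, which suffices if $\omega(V)>1/2$. If $\omega(V)\le1/2$, use instead the inequality
\[
 \frac{\omega(K)}{1-\omega(K)}\le e^{-2\Mod(K,V)}\frac{\omega(V)}{1-\omega(V)}
\]
given by spherical symmetrization.
\end{proof}

\begin{lemma}\label{lem:circle}
There is $\Lambda>1$, depending only on $f$, with the following property. Let $f^N$ be injective on an open set $V$, and let $\chi\ge0$ be Lipschitz with compact support in $V$. Suppose that $0<r<1/(2\Lambda)$, $0<\theta\le1$, and
\[
 \omega\bigl(B[x,r]\cap\{\chi\ge1\}\bigr)\ge\theta r^2,\qquad\cE(\chi;B[x,\Lambda r])\le\theta/\Lambda.
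\]
Then there is $r'\in[r\sqrt{\theta/2},r]$ such that $\chi\ge1/2$ on $\partial B[x,r']$ and $\diam f^k(B[x,r'])\le1/10$ for $0\le k<N$.
\end{lemma}

\begin{proof}
The radii $t\in[r\sqrt{\theta/2},r]$ for which $\partial B[x,t]$ meets $\{\chi\ge1\}$ have measure at least $\theta/4$ with respect to $\rd t/t$. If $\chi$ oscillated by $1/2$ on all of these circles, the Cauchy--Schwarz inequality would give $\cE(\chi;B[x,r])\ge\theta/C$. So for large $\Lambda$ we have $\chi\ge1/2$ on one of them, say on $\gamma=\partial B$, where $B=B[x,r']$.

Take $\psi\ge0$ equal to $1$ on $B[x,r]$ and to $0$ off $B[x,\Lambda r]$, with $\cE(\psi)\le1/\log\Lambda$. Then $\min\{2\chi,\psi\}$ is admissible for $(\gamma,V)$, and its energy is at most $4/\Lambda+1/\log\Lambda$. For $k<N$, the map $f^k$ is conformal on $V$ and $f$ is injective on $f^k(V)$. By Lemma \ref{lem:Green}, $\diam f^k(\gamma)\le1/(20L)$ if $\Lambda$ is large.

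We may assume $\diam B\le1/(10L)$. If $\diam f^{k-1}(B)\le1/(10L)$ and $k<N$, then $\diam f^k(B)\le1/10$. The maximum principle then gives $\diam f^k(B)\le2\diam f^k(\gamma)\le1/(10L)$, and we conclude by induction.
\end{proof}

\subsection{The key estimate}
For a rational function $g$, define the compact set
\[
 I(g;\rho,\epsilon):=\bigl\{x\in\bP^1:[g(z),z]\le\epsilon\text{ for all }z\in B[x,\rho]\bigr\}.
\]

\begin{theorem}\label{th:key}
There are absolute constants $A>1$ and $\tau_0>0$ with the following property. Let $g$ be a rational function of degree $>1$ with at most $\nu$ critical values, and let $0<\tau\le\tau_0/\nu$. Then $g$ is injective on an open neighborhood $V$ of $I(g;\tau,\tau^A)$ such that
\[
 \Mod\bigl(I(g;\tau,\tau^A),V\bigr)\ge\frac{\log(1/\tau)}{50\nu}.
\]
\end{theorem}

The degree of $g$ does not enter. The proof uses the fact that pushing forward a quadratic differential does not increase its $L^1$ norm. This is Thurston's contraction principle \cite{DH}. The idea of applying it to indifferent cycles is due to Epstein \cite{Epstein}, see also Buff--Epstein \cite{BE}. What we add is an analysis of the case of near equality.

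\begin{proof}
Put $V:=\Int I(g;\tau^{23},\tau^{46})$. If $x,x'\in V$ and $g(x)=g(x')$, then $[x,x']\le2\tau^{46}$. By Cauchy's estimate, $g$ is injective on $B[x,\tau^{23}/2]$. So $g$ is injective on $V$.

Put $K:=I(g;\tau,\tau^A)\cap\{|z|\le1\}$. It suffices to find an admissible function for $(K,V)$ of energy at most $25\nu/\log(1/\tau)$. Indeed, conjugation by $1/z$ then does the same for the other hemisphere, and we take the maximum of the two functions.

In the rest of this proof distances are Euclidean, implied constants are absolute, and $\Sigma$ is the set of finite critical values of $g$. We call a quantity \emph{negligible} if its modulus is at most $\tau^{A/C-C}$ for an absolute constant $C$ independent of $A$. Only finitely many such bounds occur, and we choose $A$ large at the end. For $x\in K$, both $g-\Id$ and $g'-1$ are negligible on $B(x,0.9\tau)$. In particular, $V$ contains the $\tau/2$-neighborhood of $K$.

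\smallskip
\emph{Step 1: an almost invariant quadratic differential.}
Put $N:=\nu+4$, and let $x_1,\dots,x_N$ be distinct points of $K$. Consider the functions
\[
 q(z)=\sum_{j=1}^N\frac{a_j}{z-x_j},\qquad\text{where }\sum_ja_jx_j^k=0\text{ for }k=0,1,2.
\]
They form a space of dimension $\nu+1$. They are $O(z^{-4})$, that is, $q\,\rd z^2$ is holomorphic at $\infty$. Set
\[
 \tilde q(\zeta):=\sum_{g(z)=\zeta}\frac{q(z)}{g'(z)^2},\qquad S(\zeta):=\sum_{g(z)=\zeta}\frac{|q(z)|}{|g'(z)|^2}.
\]
Then $|\tilde q|\le S$ and $\int_\bC S=\int_\bC|q|<\infty$. So the rational function $\tilde q$ has only simple poles and is $O(\zeta^{-3})$. Consequently
\[
 \tilde q(\zeta)=\sum_j\frac{a_j/g'(x_j)}{\zeta-g(x_j)}+\sum_{v\in\Sigma}\frac{b_v}{\zeta-v},
\]
where the $b_v$ depend linearly on $q$. As $\#\Sigma\le\nu$, we can choose $q$ so that all $b_v$ vanish and $\max_j|a_j|=1$.

Now $q-\tilde q$ is negligible at distance $\ge\tau/8$ from the $x_j$. Its $L^1$ norm is negligible too. On $\{|z|\le3\}$ this follows termwise from
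\[
 \int_{|z|\le3}\Bigl|\frac1{z-x}-\frac1{z-y}\Bigr|=O(|x-y|^{1/2}),
\]
and on $\{|z|\ge3\}$ it follows from the maximum principle for $z^3(q-\tilde q)$. Hence
\begin{equation}\label{eq:defect}
 \int_\bC(S-|\tilde q|)=\int_\bC|q|-\int_\bC|\tilde q|\quad\text{is negligible.}
\end{equation}
We also have $|z^4q(z)|\le16N$ for $|z|\ge2$. So the open set $Q:=\{|q|>\tau\}$, in which we include the poles, lies in $B(0,\tau^{-1/2})$. In Steps 2--4 we show that
\begin{equation}\label{eq:inclusion}
 Q\subset U:=\Bigl(V\cup\bigcup_{v\in\Sigma}B(v,2\tau^6)\Bigr)\cap B(0,\tau^{-1/2}).
\end{equation}
Note that $U$ contains $K$ and does not depend on the $x_j$.

\smallskip
\emph{Step 2: a path.}
Let $w\in Q$ be at distance $>\tau/4$ from the $x_j$ and $\ge2\tau^6$ from $\Sigma$. We must show that $w\in V$. By the maximum principle, the component of $Q$ containing $w$ contains a pole. So there is an arc in $Q$, at distance $\ge\tau/4$ from all the $x_j$, that joins some circle $\partial B(x_i,\tau/4)$ to $w$. On the $\tau^5$-neighborhood of this arc,
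\begin{equation}\label{eq:qbounds}
 |q'|\le\tau^{-3},\qquad\tau/2\le|q|\le\tau^{-2},\qquad\tilde q/q-1\text{ is negligible}.
\end{equation}
A maximal $\tau^6$-separated subset of the arc has $O(\tau^{-13})$ points. So within distance $O(\tau^6)$ of the arc there is a polygonal path with the same ends, having $O(\tau^{-13})$ edges of length $O(\tau^6)$.

Put $r:=\tau^{21}$. The vectors $e$ for which the translate of this path by $e$ comes within $r$ of $\Sigma$ form a set of area $O(\nu r\tau^{-7})=O(\tau^{13})$. Translate by some other $e$ with $|e|<\tau^6$, and append the segment from $w+e$ to $w$. We obtain a path $\gamma$ of length $O(\tau^{-7})$ from a point of $B(x_i,\tau/3)$ to $w$. Its $r$-neighborhood misses $\Sigma$, and \eqref{eq:qbounds} holds on its $\tau^6$-neighborhood.

\smallskip
\emph{Step 3: one branch carries almost all of $\tilde q$.}
Let $\varphi$ be the branch of $g^{-1}$ close to the identity at the initial point of $\gamma$. Continue it along $\gamma$, and put
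\[
 p:=(q\circ\varphi)(\varphi')^2/\tilde q.
\]
For every $\zeta$ on $\gamma$, this function is holomorphic on $B(\zeta,r)$. Separating the branch $\varphi$ from the others in the sum $S$ gives
\[
 S-|\tilde q|\ge|\tilde q|\bigl(|p|+|1-p|-1\bigr).
\]
The function $|p|+|1-p|-1$ is nonnegative and subharmonic. By \eqref{eq:defect}, \eqref{eq:qbounds} and the submean inequality, it is negligible on $B(\zeta,r/2)$. There $p$ takes values in a thin ellipse with foci $0$ and $1$, so $\operatorname{Im}p$ is negligible. Since $p$ is holomorphic, $p'$ is negligible on $B(\zeta,r/4)$.

At the initial point of $\gamma$, the quantities $\varphi-\Id$ and $\varphi'-1$ are negligible, and hence so is $p-1$. Integrating $p'$, we find that $p-1$ is negligible along $\gamma$, and on $B(w,r/4)$ for the final branch.

\smallskip
\emph{Step 4: this branch stays close to the identity.}
Prolong $\gamma$ by a segment to any point of $B(w,r/4)$, and continue a branch of $\sqrt q$ along it. By \eqref{eq:qbounds}, $\sqrt q=\sqrt{q(\zeta)}\,(1+O(\tau))$ on $B(\zeta,r)$ for every $\zeta$ on the path. On the largest initial subpath where $|\varphi(\zeta)-\zeta|<r$, set
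\[
 \Xi(\zeta):=\int_\zeta^{\varphi(\zeta)}\sqrt q\,\rd z,\qquad\beta:=\frac{(\sqrt q\circ\varphi)\,\varphi'}{\sqrt q},
\]
where the integral is along the segment. Then
\[
 |\Xi(\zeta)|\ge\tau|\varphi(\zeta)-\zeta|,\qquad\Xi'=(\beta-1)\sqrt q,\qquad\beta^2=p\tilde q/q.
\]
Thus $\beta^2-1$ is negligible. As $\beta$ starts near $1$, continuity shows that $\beta-1$ is negligible. Since $\Xi$ is negligible at the initial point, $\Xi$ and $\varphi-\Id$ are negligible on the subpath. For large $A$ this gives $|\varphi-\Id|<r/2$ there, so the subpath is the whole path.

Hence $\varphi-\Id$ is negligible on $B(w,r/4)$. By Rouch\'e's theorem, the image of this disk under $\varphi$ contains $B(w,r/5)$, so $g-\Id$ is negligible on $B(w,r/5)$. Since $|w|<\tau^{-1/2}$, the latter disk contains $B[w,2\tau^{23}]$. For large $A$ we get $w\in V$, which proves \eqref{eq:inclusion}.

\smallskip
\emph{Step 5: choice of the poles.}
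We claim that $M:=\Mod(K,U)\ge\log(1/\tau)/(3N)$. We may assume $M<\infty$, so that $K$ is infinite. Choose $x_1,\dots,x_N\in K$ minimizing $\sum_{i\ne j}G_U(x_i,x_j)$; these points are distinct. Take $q$ as in Step 1, numbered so that $|a_1|=1$. With $\sigma$ the measure of least Green energy on $K$, the minimality in $x_1$ gives
\[
 \sum_{j\ne1}G_U(x_1,x_j)\le\int\sum_{j\ne1}G_U(x,x_j)\,\rd\sigma(x)\le NM.
\]
By \eqref{eq:inclusion} and the maximum principle, $\log(|q|/\tau)\le\sum_jG_U(\cdot,x_j)$ on $Q$. Moreover $G_U(z,x_1)\le\log(2\tau^{-1/2}/|z-x_1|)$. Letting $z\to x_1$, we obtain
\[
 \log(1/\tau)\le\log(2\tau^{-1/2})+NM,
\]
and the claim follows.

Take $\chi$ admissible for $(K,U)$ with $\cE(\chi)\le4N/\log(1/\tau)$. If $v\in\Sigma$ is within $\tau^2$ of $K$, then $B(v,2\tau^6)\subset V$. For every other $v\in\Sigma$, take $\chi_v\ge0$ equal to $0$ on $B(v,\tau^5)$ and to $1$ off $B(v,\tau^2)$, with energy $1/(3\log(1/\tau))$. The minimum of $\chi$ and all the $\chi_v$ is admissible for $(K,V)$. Its energy is at most $5N/\log(1/\tau)\le25\nu/\log(1/\tau)$.
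\end{proof}

From now on we write $I_n(\tau):=I(f^n;\tau,\tau^A)$. For $\tau\le\tau_0/(2dn)$, Theorem \ref{th:key} and Lemma \ref{lem:Green} give an open set $V_n(\tau)\supset I_n(\tau)$ on which $f^n$ is injective, such that
\begin{equation}\label{eq:key}
 \Mod\bigl(I_n(\tau),V_n(\tau)\bigr)\ge\frac{\log(1/\tau)}{100dn},\qquad\omega(I_n(\tau))\le C\tau^{1/(50dn)}.
\end{equation}

\section{Proof of Theorem \ref{th:preimage}}\label{sec:preimage}

Denker--Przytycki--Urba\'nski \cite[Lemma 3.4]{DPU} proved the following bound for some $\delta$ and $\kappa$ depending on $f$. We need it for arbitrarily small $\delta$, with $\kappa$ fixed. For unicritical polynomials, related subexponential estimates are due to Levin--Przytycki--Shen \cite{LPS}.

\begin{proposition}\label{prop:diam}
There is $\kappa=\kappa(d)>0$ such that for every $\delta>0$ there is $C_\delta=C_\delta(f)$ with the following property. For all $a\in J(f)$, $s\in(0,1]$ and $n\ge0$, every component of $f^{-n}(B[a,s])$ has diameter at most $C_\delta e^{\delta n}s^\kappa$.
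\end{proposition}

\begin{proof}
A \emph{chain} $\bW$ of radius $s$ and length $k$ is a sequence $W_0=B[a,s],W_1,\dots,W_k$ in which $W_j$ is a component of $f^{-1}(W_{j-1})$. Every $W_j$ meets $J(f)$. An index $j\ge1$ is a \emph{hit} if $W_j$ contains a critical point. For $\lambda\ge1$, let $\bW(\lambda)$ be the chain of radius $\lambda s$ whose members $W_j(\lambda)$ contain the $W_j$.

We use two standard facts (cf.\ \cite{CJY,Mane}). Suppose that $W_j(\lambda)$ is simply connected and that $f^j$ has degree at most $D$ on it.
\begin{itemize}
\item[(a)] If $\lambda=2$, then $\diam W_j\to0$ as $s\to0$, uniformly in $a$, $j$ and the chain.
\item[(b)] There is $K=K(D)\ge2$ such that if $\lambda=K$ and $\diam W_j(K)\le1/100$, then $B[x,3\diam W_j]\subset W_j(K)$ for every $x\in W_j$.
\end{itemize}
Indeed, in Riemann coordinates $f^j$ is a Blaschke product. So $W_j$ is covered by $D$ disks of pseudo-hyperbolic radius $\lambda^{-1/D}$ in $W_j(\lambda)$, and (b) follows from Koebe's theorems. For (a), fix two cycles of period $>1$. For small $s$ the set $W_j(2)$ omits one of them, so by Koebe's theorems it contains $B[x,(\diam W_j)/C(f,D)]$ for every $x\in W_j$. Now take $x\in J(f)$, and use that $\inf_{x\in J(f),\,j\ge0}\diam f^j(B[x,\rho])>0$ for every $\rho>0$.

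Put $b:=2d-1$, $D:=d^{b^2}$, $K:=K(D)$ and $\Gamma:=2^{b+1}K^2$. Fix an integer $\ell\ge1$. No critical point in $J(f)$ is periodic. So there is $\epsilon\in(0,1/100)$ such that a set of diameter $\le\epsilon$ meeting $J(f)$ contains at most one critical value, no critical point in $F(f)$, and no pair $c,f^p(c)$ with $c\in\Crit(f)$ and $1\le p\le2\ell$. Call such sets \emph{small}. If $W_j$ is small and simply connected, then $W_{j+1}$ is simply connected. Also,
\begin{equation}\label{eq:apart}
 \text{if $W_i$ is small, $i<j$ and $W_i\cap W_j\cap\Crit(f)\ne\emptyset$, then $j-i>2\ell$.}
\end{equation}
Let $\sigma(\bW)$ be the largest size of a set of hits with mutual distances $>\ell$, and put
\[
 \Pi(\bW):=3k/\ell-\sigma(\bW)\ge-1.
\]

\emph{Claim.} There is $s_0=s_0(f,\ell)>0$ such that every chain $\bW$ of radius $s\le s_0$ can be replaced by a chain $\bW'$ of radius $\Gamma s$ whose last member contains $W_k$ and for which $\Pi(\bW')\le\Pi(\bW)$. Moreover, either $\Pi(\bW')\le\Pi(\bW)-1$, or the diameter of the last member is at least doubled.

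Granting this, start with a chain of length $n$ and repeat the replacement until the radius exceeds $s_0$. This takes at least $\log(s_0/s)/\log\Gamma$ steps, and all but $3n/\ell+1$ of them double the diameter. Hence
\[
 \diam W_n\le2^{3n/\ell+1}(s/s_0)^\kappa,\qquad\kappa:=\log2/\log\Gamma.
\]
As $\ell$ is arbitrary, the proposition follows.

We now prove the Claim. If $\bW(\Gamma)$ has a hit at distance $>\ell$ from all hits of $\bW$, take $\bW'=\bW(\Gamma)$; then $\sigma$ increases. So assume there is no such hit. Let $j_*$ be the $b$-th hit of $\bW$, or $j_*=k$ if there are fewer than $b$ hits. Let $j_1<\dots<j_h$ be the hits of $\bW$ up to $j_*$. All hits of $\bW(\Gamma)$ up to $j_*$ lie in the $h\le b$ windows $[j_\mu-\ell,j_\mu+\ell]$. We first show that
\begin{equation}\label{eq:control}
 \text{for $j\le j_*$, $W_j(K^2)$ is small and simply connected, and $\deg(f^j|W_j(K^2))\le D$.}
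\end{equation}

For $0\le\mu\le h$, consider the indices $j\le j_*$ that precede the $(\mu+1)$-th window (all $j\le j_*$ if $\mu=h$). We check by induction on $\mu$ that for these indices $W_j(2^{-\mu}\Gamma)$ is simply connected, and that at most $\mu b$ of them are hits of $\bW(2^{-\mu}\Gamma)$. This is clear for $\mu=0$. Suppose it holds for some $\mu<h$, and pass to $\bW(2^{-\mu-1}\Gamma)$. By (a), its member of index $\max\{0,j_{\mu+1}-\ell-1\}$ has diameter as small as we wish, provided $s_0$ is small. So we may assume that this member and the next $2\ell+1$ are small. They are then simply connected, and by \eqref{eq:apart} each critical point lies in at most one of them. After them the pullbacks are univalent until the next window. This completes the induction. One more use of (a) gives \eqref{eq:control}; note that simple connectivity persists when the radius decreases, by the maximum principle.

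If $\bW$ has fewer than $b$ hits, take $\bW'=\bW(\Gamma)$. By \eqref{eq:control} and (b), the diameter of the last member is at least doubled.

Otherwise, since $b>\#\Crit(f)$, there are $i<j\le j_*$ and a critical point $c\in W_i\cap W_j$. Here $c\in J(f)$ and $p:=j-i>2\ell$. If $\diam W_i(K)\le\diam W_j$, then by (b) the map $f^p$ sends $B[c,3\diam W_j]\subset W_j(K)$ into itself, contrary to $c\in J(f)$. So $\diam W_j<\diam W_i(K)$, and (b) applied to $\bW(K)$ gives $W_j\subset W_i(K^2)$. We can therefore cut out the indices in $(i,j]$: there is a chain $\bW'$ of length $k-p$ with
\[
 W'_l=W_l(\Gamma)\quad(l\le i),\qquad W'_l\supset W_{l+p}\quad(l\ge i).
\]
From a separated set of hits we lose at most $p/\ell+1$ elements in the cut, and at most one more at the junction. So $\sigma$ drops by at most $2p/\ell$, and $\Pi$ drops by at least $p/\ell>1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:preimage}]
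Suppose that $f^n$ has degree at most $D$ on every component $W$ of $f^{-n}(B[a,s])$, and that Lemma \ref{lem:Green} applies to each $W$. For $s'<s$, the part of $f^{-n}(\overline{B[a,s']})$ in $W$ has modulus at least $\log(s/s')/D$ in $W$. Summing the area bounds over $W$ gives $\omega(f^{-n}(B[a,s']))\le C(s'/s)^{2/D}$, and hence
\begin{equation}\label{eq:degree}
 m(f^n,a)\le\log(1/s)+CD.
\end{equation}

Let $a\in J(f)$, fix $t>0$, and put $s=e^{-tn}$. By Proposition \ref{prop:diam}, for large $n$ all members of a chain of radius $s$ and length $n$ have diameter at most $e^{-\kappa tn/2}$. Przytycki \cite{Prz93} proved that $[c,f^p(c)]\ge e^{-Cp}$ for all $c\in\Crit(f)\cap J(f)$ and $p\ge1$. So two members containing the same critical point have indices at least $tn/C$ apart. Thus $D$ is bounded in terms of $f$ and $t$, and \eqref{eq:degree} gives $\limsup_n\sup_{a\in J(f)}m(f^n,a)/n\le t$. Now let $t\to0$.

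Next let $a\in F(f)$ lie on no (super)attracting cycle. By the classification of Fatou components, there is a disk $B=B[a,s]\subset F(f)$ that either lies in a rotation domain or is disjoint from all $f^p(B)$, $p\ge1$. Suppose that a critical point $c$ lies in two members of a sequence of successive pullbacks of $B$. Then $B$ meets some $f^p(B)$, and the Fatou component of $c$ is periodic and in the same cycle as that of $a$. This is impossible, as rotation domains contain no critical point. So \eqref{eq:degree} holds with $D=d^{2d-2}$, and $m(f^n,a)=O(1)$.

Finally, if $a$ lies on a (super)attracting cycle, then a neighborhood of the cycle converges to it at least geometrically, so $\liminf_nm(f^n,a)/n>0$.
\end{proof}

\section{Proof of Theorem \ref{th:periodic}}\label{sec:periodic}

Put $E_n(s):=\{z:[f^n(z),z]<s\}$. We first show that most of $E_n(s)$ lies in $I_n(\tau)$ when $s$ is much smaller than $\tau$.

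\begin{lemma}\label{lem:thin}
If $0<s\le\tau\le1/(Cn)$, then
\[
 \omega(E_n(s))\le\omega(I_n(\tau))+Cn\tau+C\exp\Bigl(-\frac{\log s}{C\log\tau}\Bigr).
\]
\end{lemma}

\begin{proof}
Put $g:=f^n$ and $\rho:=\sqrt\tau$. The points within chordal distance $2\rho$ of a critical value of $g$ have total area at most $Cn\tau$. Let $X$ be the set of the remaining points of $E_n(s)\setminus I_n(\tau)$. Fix $x\in X$, and rotate the sphere so that $x=0$.

The branch $\varphi$ of $g^{-1}$ with $\varphi(g(0))=0$ is defined on $B(g(0),\rho)$, and $f$ is injective on its image. By \eqref{eq:Green} and the conformal invariance of Green functions, $[\varphi(w),0]\le C|w-g(0)|/\rho$. So $\varphi$ has no pole in $B(g(0),\rho/C)$. By Koebe's one-quarter theorem, its image contains $B(0,R)$, where
\[
 R=R_x:=\frac{\rho}{C\max\{1,|g'(0)|\}}.
\]
Thus $h:=g-\Id$ is holomorphic on $B(0,R)$, and $|h|\le1$ there. Moreover $\sup_{B(0,R/2)}|h|\ge\tau^A$. If $|g'(0)|\ge2$, this follows from Cauchy's estimate. Otherwise $B(0,R/2)\supset B[0,\tau]$, and it follows from $x\notin I_n(\tau)$.

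We use the following consequence of Cartan's lemma \cite[Lecture 11]{Levin}. If $h$ is holomorphic on $B(0,R)$, $|h|\le1$ and $\sup_{B(0,R/2)}|h|\ge e^{-T}$, then $\{|h|\le e^{-tT}\}\cap B(0,R/2)$ has area at most $CR^2e^{-t/C}$ for all $t>0$, with $C$ absolute. Since $|h|\le2s$ on $E_n(s)\cap B(0,R)$, we get
\[
 \omega\bigl(E_n(s)\cap B[x,R_x/4]\bigr)\le CR_x^2\exp\Bigl(-\frac{\log s}{C\log\tau}\Bigr).
\]
By Vitali's covering lemma, $X$ is covered by disks $B[x,R_x/4]$ for which the $B[x,R_x/20]$ are disjoint. Summing over them proves the lemma.
\end{proof}

\begin{lemma}\label{lem:vanish}
For every $\delta>0$, we have $\omega(I_n(e^{-\delta n}))\to0$ as $n\to\infty$.
\end{lemma}

\begin{proof}
Write $I_n$ and $V_n$ for $I_n(e^{-\delta n})$ and $V_n(e^{-\delta n})$. By \eqref{eq:key}, for large $n$ there are admissible functions $\chi_n$ for $(I_n,V_n)$ with bounded energies.

Suppose that $\omega(I_n\cap J(f))\not\to0$. Along a subsequence, the indicator functions of $I_n\cap J(f)$ converge weakly to a function $\psi\ne0$ supported in $J(f)$, and the measures $\cE(\chi_n;\cdot)$ converge weakly to a finite measure. Choose a Lebesgue point $x\in J(f)$ of $\psi$ that is not an atom of this measure and has $\theta:=\psi(x)/2>0$. For a small fixed $r$, Lemma \ref{lem:circle} applies to $\chi_n$, with $N=n$, for all large $n$ in the subsequence. So all forward images of $B[x,r\sqrt{\theta/2}]$ have diameter at most $1/10$. This contradicts $x\in J(f)$.

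It remains to see that a non-periodic $x\in F(f)$ lies in only finitely many $I_n$. This is clear unless $x$ is in a rotation domain, say of period $p$ and rotation number $\alpha$. In that case $[f^n(x),x]$ is bounded below for $p\nmid n$. For $q_k\le j<q_{k+1}$, we have $[f^{pj}(x),x]\ge1/(C_xq_{k+1})$. This is $e^{-o(j)}$, because $\log q_{k+1}=o(q_k)$ by Theorem \ref{th:Brjuno}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:periodic}]
We have
\[
 \frac{m(f^n,\Id)}n=\int_0^\infty\omega\bigl(E_n(e^{-tn})\bigr)\rd t.
\]
For $t\ge1$ and large $n$, apply Lemma \ref{lem:thin} and \eqref{eq:key} with $\tau=e^{-n\sqrt t}$. They bound the integrand by $Ce^{-\sqrt t/C}$, which already gives $m(f^n,\Id)=O(n)$.

For fixed $t>0$ and $0<\delta<t$, Lemmas \ref{lem:thin} and \ref{lem:vanish} with $\tau=e^{-\delta n}$ give
\[
 \limsup_{n\to\infty}\omega\bigl(E_n(e^{-tn})\bigr)\le Ce^{-t/(C\delta)}.
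\]
Letting $\delta\to0$ shows that the integrand tends to $0$ pointwise. Now \eqref{eq:main} follows by dominated convergence, and \eqref{eq:rate} follows from \eqref{eq:test}.

For the converse, we define $\alpha$ by choosing its partial quotients $a_k$ recursively. Put $a_{k+1}=1$, except at indices $k_1<k_2<\cdots$ chosen so that $n_i:=q_{k_i}$ satisfies $n_i\ge4^i$ and $\epsilon_{n_i}\le4^{-i}$. There put $a_{k_i+1}=\lceil\exp(2^{-i}n_i)\rceil$. Since $q_{k+1}\le2a_{k+1}q_k$, the number $\alpha$ is a Brjuno number. By \cite{Brjuno}, $f(z)=e^{2\pi i\alpha}z+z^d$ has a Siegel disk at $0$.

Take smooth probability measures $\sigma_1$ and $\sigma_2$ with compact supports in this disk and in the basin of $\infty$ minus $\{\infty\}$, respectively. Choose a smooth $\phi$ with $\rd\rd^c\phi=\sigma_1-\sigma_2$. We have $[f^{n_i},\Id]=O(1/q_{k_i+1})$ on the support of $\sigma_1$, and $\log[f^{n_i},\Id]=O(1)$ on that of $\sigma_2$. By \eqref{eq:potential}, for large $i$,
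\[
 \Bigl|\int\phi\bigl([f^{n_i}=\Id]-(d^{n_i}+1)\mu_f\bigr)\Bigr|\ge2^{-i}n_i-O(1)\ge2^{i-1}\epsilon_{n_i}n_i.\qedhere
\]
\end{proof}

\section{Proof of Theorem \ref{th:Brjuno}}\label{sec:Brjuno}

We show that each term of the Brjuno series is bounded, up to a summable error, by a constant times the decrease of a bounded monotone conformal invariant. Buff--Ch\'eritat \cite{BC} used a scheme of this kind for quadratic polynomials, with conformal radii and parabolic explosion. Here the decrease comes from Theorem \ref{th:key}.

Replacing $f$ by an iterate, we assume that the rotation domain is fixed. Choose a closed round disk $K$ and $r_0>0$ such that the closed $2r_0$-neighborhood $K'$ of $K$ lies in this domain. In this section constants may depend on $K$ and $r_0$. The linearization gives
\begin{equation}\label{eq:rotation}
 [f^{jq_k}(z),z]\le Cj/q_{k+1}\quad\text{for }z\in K',\ j\ge1.
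\end{equation}
Define
\[
 \cM(N):=\sup\{\Mod(K,\Omega):\Omega\supset K\text{ is open and $f^N$ is injective on $\Omega$}\}.
\]
This is positive and nonincreasing in $N$, and $\cM(1)<\infty$ by Lemma \ref{lem:Green}.

\begin{proposition}\label{prop:step}
If $k$ is large and $\log q_{k+1}\ge q_k^{3/5}$, then
\[
 \cM(q_k)\ge\bigl(1-q_k^{-1/10}\bigr)\cM(q_{k+1})+\frac{\log q_{k+1}}{200Ad\,q_k}.
\]
\end{proposition}

\begin{proof}
Put
\[
 n:=q_k,\quad g:=f^n,\quad T:=\log q_{k+1},\quad\theta:=n^{-1/10},\quad\tau:=e^{-T/(2A)},\quad M:=\lceil e^{T/2}\rceil.
\]
For large $k$ we have $Mn<q_{k+1}$ and $\tau\le\tau_0/(2dn)$.

Let $\Omega\supset K$ be a smoothly bounded domain such that $f^{q_{k+1}}$ is injective on a neighborhood of $\overline\Omega$. Such domains suffice to compute $\cM(q_{k+1})$. Let $u$ be the Lipschitz function that equals $1$ on $K$, vanishes off $\Omega$, and is harmonic on $\Omega\setminus K$. We claim that for large $k$, independently of $\Omega$,
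\begin{equation}\label{eq:spread}
 \{u\ge\theta\}\subset I_n(\tau).
\end{equation}
Since $\Mod(K,\{u>\theta\})=(1-\theta)\Mod(K,\Omega)$, the claim together with \eqref{eq:Grotzsch} and \eqref{eq:key} gives
\[
 \cM(n)\ge\Mod(K,V_n(\tau))\ge(1-\theta)\Mod(K,\Omega)+\frac{T}{200Adn},
\]
which proves the proposition.

To prove \eqref{eq:spread}, we first bound $[g^j,\Id]$ on $\Omega$ for $1\le j\le M$. Let $P_j$ be the Green potential in $\Omega$ of the measure $\omega+(g^j)^*\omega$. The map $g^j$ is conformal on $\Omega$, and $f$ is injective on both $\Omega$ and $g^j(\Omega)$. So \eqref{eq:Green} gives $0\le P_j\le C$. The function $\log[g^j,\Id]-P_j$ is subharmonic and nonpositive on $\Omega$. By \eqref{eq:rotation}, it is at most $C-T/2$ on $K$. The maximum principle yields
\begin{equation}\label{eq:two}
 [g^j,\Id]\le Ce^{-Tu/2}\quad\text{on }\Omega,\quad1\le j\le M.
\end{equation}

Now let $u(x)\ge\theta$. If $x$ is within $r_0$ of $K$, then $x\in I_n(\tau)$ by \eqref{eq:rotation}. Otherwise $u$ is subharmonic on $B[x,r_0]$. Put $r:=\exp(-n^{2/5})$. The submean inequality and $u\le1$ give
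\[
 \omega\bigl(B[x,r]\cap\{u\ge\theta/2\}\bigr)\ge\theta r^2/2.
\]
On $B[x,r_0]$ we have $\Delta(u^2)=2|\nabla u|^2$ and $0\le u^2\le1$. So Jensen's formula gives, with $\Lambda$ from Lemma \ref{lem:circle},
\[
 \cE(u;B[x,\Lambda r])\le\frac1{2\log(r_0/(\Lambda r))}=O(n^{-2/5})=o(\theta^3).
\]
Hence Lemma \ref{lem:circle} applies to $\chi=2u/\theta$, with $N=q_{k+1}$ and with $\theta/2$ in place of $\theta$. We obtain a disk $B=B[x,r']$ with $r'\ge r\sqrt\theta/2$, such that $u\ge\theta/4$ on $\partial B$ and $\diam g^j(B)\le1/10$ for $j\le M$.

Rotate the sphere so that $x=0$. Since $T\theta\ge\sqrt n$, \eqref{eq:two} gives $|g^j-\Id|\le Ce^{-\sqrt n/8}$ on $\partial B$. By the diameter bound, $g^j$ has no pole in $B$. Therefore
\[
 |g^j-\Id|\le Ce^{-\sqrt n/8}=o(r')\quad\text{on }B,\quad0\le j\le M.
\]
We improve this by averaging. The function $H:=\frac1M\sum_{j=0}^{M-1}g^j$ satisfies $|H'-1|\le1/2$ on $B(0,3r'/4)$, and $g$ maps $B(0,r'/2)$ into this disk. So for $z\in B(0,r'/2)$,
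\[
 |g(z)-z|\le2|H(g(z))-H(z)|=\frac{2|g^M(z)-z|}M\le e^{-T/2}=\tau^A.
\]
As $\tau=o(r')$, we conclude that $x\in I_n(\tau)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:Brjuno}]
By Proposition \ref{prop:step} and the monotonicity of $\cM$, every large $k$ satisfies
\[
 \frac{\log q_{k+1}}{q_k}\le q_k^{-2/5}+200Ad\Bigl(\cM(q_k)-\cM(q_{k+1})+\cM(1)q_k^{-1/10}\Bigr).
\]
The differences telescope and $q_k$ grows at least geometrically, so the right hand side is summable.
\end{proof}

\section{Proof of Theorem \ref{th:H}}\label{sec:H}

There are only finitely many periodic points in $F(f)$, so we may assume $E\subset J(f)$. Fix $\epsilon>0$ with $e^{10\epsilon}<\eta$. Implied constants may now depend on $\epsilon$. Let $\varrho(x)$ be the chordal distance from $x$ to $\Crit(f)$. The local form of $f$ gives $f^\#\le C\varrho$, and
\begin{equation}\label{eq:distortion}
 \biggl|\frac{[f(x),f(y)]}{f^\#(x)[x,y]}-1\biggr|\le C\frac{[x,y]}{\varrho(x)}\quad\text{if }0<[x,y]\le\varrho(x)/C.
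\end{equation}
For a fixed point $z\in J(f)$ of $f^n$, write $z_j:=f^j(z)$ and
\[
 R(z):=\min_{0\le j<n}\frac{\varrho(z_j)}{(f^j)^\#(z)}.
\]
Since $(f^n)^\#(z)\ge1$, we have $\varrho(z_j)\ge L^{-n}/C$ and $L^{-2n}/C\le R(z)\le1$.

\begin{lemma}\label{lem:count}
The disk $B[z,e^{-\epsilon n}R(z)]$ contains $O(n)$ fixed points of $f^n$.
\end{lemma}

\begin{proof}
Let $n$ be large, and put $R:=R(z)$ and $\rho:=e^{-\epsilon n}R$. By \eqref{eq:distortion} and induction, $f^j(B[z,R/n^2])\subset B[z_j,2(f^j)^\#(z)R/n^2]$ for $j\le n$. For $j=n$ the last radius is at most $2L/n^2$. Rotate the sphere so that $z=0$. Then $h:=f^n-\Id$ is holomorphic on $B(0,R/n^2)$, and $|h|\le1$ there.

If $h$ has $k$ zeros in $B[0,\rho]$, then dividing by the corresponding Blaschke factors gives
\[
 |h|\le(Cn^2e^{-\epsilon n})^k\le e^{-\epsilon nk/2}\quad\text{on }B[0,2\rho].
\]
Put $\tau:=e^{-\epsilon nk/(2A)}$, and recall that $\log(1/\rho)=O(n)$. If $\tau>\rho$, then $k=O(1)$. Otherwise $B[0,\rho]\subset I_n(\tau)$, so \eqref{eq:key} gives $\rho^2\le Ce^{-\epsilon k/(100Ad)}$, and $k=O(n)$.
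\end{proof}

\begin{proof}[Proof of Theorem \ref{th:H}]
Near each $c\in\Crit(f)$, choose coordinates in which $f$ is $\zeta\mapsto\zeta^{\deg_cf}$. Divide this neighborhood into $4d$ sectors of equal angle. For $x,y$ in one sector,
\begin{equation}\label{eq:sector}
 [f(x),f(y)]\ge f^\#(x)[x,y]/C.
\end{equation}
Let $\ell$ be a large integer. Choose $r_1>0$ so that the disks $B[c,4r_1]$ are disjoint, lie in these neighborhoods, and miss $J(f)$ when $c\in F(f)$. We also require that, for $c\in J(f)$, no point of $B[c,4r_1]$ returns to this disk within $\ell$ steps. By \eqref{eq:distortion}, there is $r\in(0,r_1)$ such that
\begin{equation}\label{eq:away}
 [f(x),f(y)]\ge e^{-\epsilon}f^\#(x)[x,y]\quad\text{if }\varrho(x)\ge r_1\text{ and }[x,y]\le r.
\end{equation}

Let $E$ be as in the theorem. Call $j\in[0,n)$ \emph{critical} if $f^j(E)$ meets some $B[c,r_1]$; then $f^j(E)\subset B[c,2r_1]$. There are at most $2d(n/\ell+1)$ critical times. Classify the points $z\in E$ by recording, at each critical time $j$, the sector containing $z_j$ and the integer part of $\log(1/\varrho(z_j))/(\epsilon n)$. The number of possible records at one time is bounded independently of $n$ and $\ell$. Hence, if $\ell$ and then $n$ are large, there are at most $e^{\epsilon n}$ classes, and the product of the constants $C$ in \eqref{eq:sector} over the critical times is at most $e^{\epsilon n}$.

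Let $z$ and $w$ be in the same class. For $0\le j<n$ we have
\[
 e^{-2\epsilon n}(f^j)^\#(z)[z,w]\le[z_j,w_j]\le2e^{\epsilon n}\varrho(z_j).
\]
The first inequality follows from \eqref{eq:sector} and \eqref{eq:away}. The second follows from the record if $j$ is critical, and from $r<r_1$ otherwise. Thus $[z,w]\le2e^{3\epsilon n}R(z)$.

Choose $z$ with the least value of $R(z)$ in its class. The class is then covered by $O(e^{8\epsilon n})$ disks of radius $e^{-\epsilon n}R(z)$ centered at its own points. By Lemma \ref{lem:count}, each of them contains $O(n)$ fixed points of $f^n$. So $\#E=O(ne^{9\epsilon n})$, which is at most $\eta^n$ for large $n$.
\end{proof}

\end{document}
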